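\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\D}{i\partial\bar\partial}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\epsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title{The Rate of Degeneration of K\"ahler-Einstein Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Gromov-Hausdorff distance between two K\"ahler-Einstein Fano varieties is bounded by a power of their distance in the K-moduli space. The estimate is uniform on the whole moduli space and holds in every dimension. It needs no assumption on singularities, smoothability or automorphisms. We also prove the reverse estimate, once isometric varieties are taken into account, so the metric and algebraic distances are bi-H\"older equivalent. Along the way we obtain the H\"older continuity of the Weil-Petersson potential and a quantitative form of the Bando-Mabuchi uniqueness theorem.
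\end{abstract}

\section*{Introduction}

This paper concerns the dependence of a K\"ahler-Einstein (KE) metric,
$$\operatorname{Ric}(\omega)=\omega,$$
on the underlying $\Q$-Fano variety, i.e., a normal projective variety with log-terminal singularities and ample anticanonical divisor. We compare metrics on different varieties by the Gromov-Hausdorff (GH) distance.

In \cite[Theorem 3.1.1]{Sp12}, C. Spotti considered a KE Del Pezzo surface with only nodes and with finite automorphism group. He proved by gluing that its generic partial smoothings are KE and converge to it in the GH sense. O. Biquard and Y. Rollin \cite{BR15} treated more general orbifold surfaces, again without vector fields and under a non-degeneracy condition on the smoothing. These constructions come with explicit error estimates.

The hypotheses were later removed by compactness arguments based on the work of S. Donaldson and S. Sun \cite{DS14}. GH continuity on the smoothable part of the K-moduli space was proved for surfaces by Y. Odaka, C. Spotti and S. Sun \cite{OSS16}, and in all dimensions in \cite{SSY16,LWX19,O15}. Very recently B. Guo, J. Song and J. Sturm \cite{GSS26a} extended the metric theory and the partial $C^0$ estimate to non-smoothable varieties. They pointed out that this opens the way to comparing the metric and algebraic moduli spaces in general.

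Compactness gives no rate of convergence. The H\"older estimates of \cite{GKSS25,GSS26b} and the stability theorem of \cite{GSS26c} compare points, or metrics, on one variety. To our knowledge, a rate for varying varieties was known only in special situations where a perturbation or gluing construction applies. Here we prove a two-sided power estimate on the entire K-moduli space, taking the results of \cite{GSS26a} as input. We use no model for the metric near the singularities.

\subsection*{Brief outline of the content}

\emph{Section 1} states the results and \emph{Section 2} recalls the known facts that we use. In \emph{Section 3} we transplant a KE potential to nearby varieties with polynomial error. In \emph{Section 4} we show that KE metrics vary little along a disc on which the Weil-Petersson potential is almost harmonic. This takes the place of inverting the linearized equation. The upper bound is proved in \emph{Section 5} and the lower bound in \emph{Section 6}.

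\section{Statement of the Theorem, remarks and first applications}

Fix $n\geq2$ and $V>0$. Let $M$ be the K-moduli space of $n$-dimensional $\Q$-Fano varieties with $(-K_X)^n=V$. Fix a projective embedding of $M$ and write $|x-y|$ for the Fubini-Study distance. Each $x\in M$ determines a KE variety $X_x$, which is a compact metric space. Put
$$\mathcal R:=\{(x,y)\in M\times M \mid X_x \mbox{ is isometric to } X_y\}.$$
In general $\mathcal R$ is larger than the diagonal, because conjugating a variety, or one factor of a product, does not change the metric.

\begin{thm}\label{MT}
There are $C,\alpha>0$ such that for all $x,y\in M$
$$C^{-1}\dist\big((x,y),\mathcal R\big)^{1/\alpha}\leq d_{GH}(X_x,X_y)\leq C\dist\big((x,y),\mathcal R\big)^{\alpha}.$$
In particular
\begin{equation}\label{up}
d_{GH}(X_x,X_y)\leq C|x-y|^\alpha .
\end{equation}
\end{thm}

\begin{cor}
Let $\X\to\Delta$ be any $\Q$-Gorenstein deformation, over a disc, of a KE $\Q$-Fano variety $X_0$. For small $t$, let $X_t^{ps}$ be the K-polystable degeneration of $X_t$. Then for small $s,t$
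$$d_{GH}(X_s^{ps},X_t^{ps})\leq C_{\X}|s-t|^{\alpha},$$
where $\alpha$ depends only on $n$ and $V$. If $Aut(X_0)$ is finite, then $X_t^{ps}=X_t$.
\end{cor}

\begin{proof}
K-semistability and K-stability are open conditions \cite{X25}. The map to $M$ is holomorphic, hence locally Lipschitz, and we apply (\ref{up}).
\end{proof}

The CM line bundle on $M$ has a natural metric whose curvature is the Weil-Petersson current. Its local weights $\Psi$ are recalled in Section 2. C. Li, X. Wang and C. Xu proved that they are continuous in the smoothable case \cite{LWX18}.

\begin{thm}\label{WP}
The Weil-Petersson potentials $\Psi$ are locally H\"older continuous on $M$.
\end{thm}

\begin{rmk}
Estimate (\ref{up}) cannot be improved to a Lipschitz bound. Take a generic smoothing $X_t$ of the Cayley cubic $X_0$. By \cite[Proposition 3.3.2]{Sp12}, its KE metric is $(1+o(1))$-bi-Lipschitz to a glued metric with bounded geometry at scale $|t|^{1/4}$. No pointed limit at that scale is $\C^2/\pm1$, so $d_{GH}(X_t,X_0)\geq c|t|^{1/4}$. Thus $\alpha\leq\frac14$ for cubic surfaces.
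\end{rmk}

\section{Main definitions and first properties}

The letters $C$ and $a$ denote large and small positive constants. They may change from line to line and are uniform over $M$. We often use the {\L}ojasiewicz inequality: if $f,g$ are continuous semialgebraic functions on a compact set and $f^{-1}(0)\subseteq g^{-1}(0)$, then $|g|\leq C|f|^a$.

\subsection*{The parameter space}

For the following facts see \cite{X25,LXZ22}. For $m$ sufficiently divisible, $L:=-mK_X$ embeds every K-semistable $X$ of dimension $n$ and degree $V$ as a projectively normal subvariety of $\p^N$. The integer $N$ is locally constant on $M$. The pairs
$$h=(X,\mbox{ a basis of }H^0(X,L))$$
form a quasi-projective variety $Z$, possibly reducible. It is a $\C^*$-bundle over a locally closed subset of the Hilbert scheme, and it carries a flat family $X_h\subseteq\p^N$ with $\mathcal O(1)=-mK_{\X/Z}$. The map $\pi:Z\to M$ is a good quotient by $GL(N+1)$, and $M$ is projective. A multiple of the CM line bundle, the dual of the Deligne pairing $\langle-K_{\X/Z}\rangle^{n+1}$, descends to $M$. We measure distances in $Z$ using a projective embedding.

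We write metrics $\phi$ on $-K_X$ additively. Thus $e^{-\phi}$ is a measure, and $|S|_\phi^2=|S|^2e^{-km\phi}$ for $S\in H_k:=H^0(X,L^k)$. We give $H_k$ the norm $\|S\|^2=\int|S|^2_\phi e^{-\phi}$. On $X_h$ we have $\phi_{FS}=\frac1m\log\sum|z_i|^2$, with curvature $\omega_0$.

\subsection*{KE varieties in Tian's gauge}

A $\Q$-Fano variety is KE if and only if it is K-polystable \cite{B16,L22,LXZ22}, and the KE metric is unique up to automorphisms \cite{BBEGZ19}. We write it as $\omega=\D\phi$, where $\phi$ is bounded and
$$\mu:=e^{-\phi}=\frac{\omega^n}{(2\pi)^nV}$$
is a probability measure.

\begin{thm}[B. Guo, J. Song, J. Sturm {\cite[Corollaries 1.1, 1.2, Theorem 1.4]{GSS26a}}]\label{GSS}
The metric completion of $(X^{reg},\omega)$ is a non-collapsed $RCD(1,2n)$ space homeomorphic to $X$, with metric regular set $X^{reg}$. For $m$ sufficiently divisible, every $k\geq1$ and every orthonormal basis $(s_i)$ of $H_k$,
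\begin{equation}\label{pc0}
C^{-1}k^n\leq\sum|s_i|^2_\phi\leq Ck^n .
\end{equation}
\end{thm}

We use three standard consequences. First, the diameter is at most $C$, and $\mu(B(p,r))\geq r^{2n}/C$ for $r\leq1$. Second, for a Borel function $g\geq0$ we have the segment inequality \cite{CC96,R08}
\begin{equation}\label{seg}
\iint\Big(\inf_\gamma\int_\gamma g\Big)d\mu(p)\,d\mu(q)\leq C\int g\,d\mu,
\end{equation}
where $\gamma$ runs over the minimal geodesics from $p$ to $q$. Third, Moser iteration gives $|\nabla S|\leq C\|S\|$ for $S\in H_1$ \cite[Proposition 19]{Sz24}.

Let $\K\subseteq Z$ be the set of KE varieties with an orthonormal basis of $H_1$ (Tian's gauge). It meets each fibre of $\pi$ in one $U(N+1)$-orbit. For $h\in\K$ we write $\phi=\phi_{FS}+u$. The estimates above give
$$|u|\leq C,\qquad \omega_0\leq C\omega .$$

A bounded metric $\phi$ and a basis of $H_1$ define a measure $\nu$ on $\C^{N+1}$ as follows. Lift $e^{-\phi}$ to an $S^1$-invariant measure on the unit circle bundle of $L^{-1}$, and push it forward by the basis. For $h\in\K$ we get a probability measure $\nu_h$ with support
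$$\Sigma_h=\{z \mid [z]\in X_h,\ |z|^2=e^{-mu([z])}\}.$$
By the gradient and volume estimates,
\begin{equation}\label{mass}
\nu_h(B(z,r))\geq r^{2n+1}/C\qquad(z\in\Sigma_h,\ r\leq1).
\end{equation}
We compare such measures through their Fourier transforms:
$$\rho(\nu,\nu'):=\int_{\C^{N+1}}|\hat\nu(\xi)-\hat\nu'(\xi)|\,(1+|\xi|)^{-2N-8}d\xi .$$
This distance is $U(N+1)$-invariant and continuous under weak convergence. Hence
$$\delta(x,y):=\min\{\rho(\nu_h,\nu_{h'}) \mid h,h'\in\K,\ \pi(h)=x,\ \pi(h')=y\}$$
satisfies the triangle inequality on $M$.

We will need cut-off functions. Let $G$ be a homogeneous polynomial of bounded degree, not identically zero on $X$, and let $|G|$ be its Fubini-Study norm. For $r<R$ set
$$\zeta_{r,R}:=1+\frac{\log\max(|G|,r)-\log\max(|G|,R)}{\log(R/r)} .$$
This function is $0$ where $|G|\leq r$ and $1$ where $|G|\geq R$. The current $\log(R/r)\,\D\zeta_{r,R}$ is a difference of two closed positive currents with bounded potentials, whose class is a bounded multiple of $c_1(X)$. Integration by parts gives
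\begin{equation}\label{cut}
\int|\nabla\zeta_{r,R}|^2d\mu\leq \frac C{\log(R/r)} .
\end{equation}

\subsection*{The Ding functional}

Fix an open set $U\subseteq M$ and a frame over $U$ of the descended CM bundle. Let $X$ lie over $U$ and let $\phi$ be a bounded plurisubharmonic (psh) metric on $-K_X$. Let $\E(\phi)$ be the weight of the Deligne metric in the dual frame, scaled so that $\E(\phi+c)=\E(\phi)+c$. It is increasing in $\phi$ and depends only on the isomorphism class of $(X,\phi)$. We use the following two properties \cite{Z96}, \cite[Section 2]{B16}.
\begin{itemize}
\item On $X_h$,
\begin{equation}\label{En}
\E(\phi_{FS}+v)=c(h)+\frac1{(n+1)(2\pi)^nV}\sum_{j=0}^n\int_{X_h}v\,(\omega_0+\D v)^j\wedge\omega_0^{n-j}.
\end{equation}
Up to a smooth function, $c(h)$ is a constant multiple of the average of $\log|R_h|$ over a product of spheres, where $R_h$ is the Chow form.
\item If $\phi$ is a bounded psh metric on a family over a disc, the distributional Laplacian of $\E(\phi_t)$ is a constant multiple of the push-forward of $(\D\phi)^{n+1}$.
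\end{itemize}
The function $c$ is locally H\"older. Indeed,
$$\big|\log|R|-\log|R'|\big|\leq a^{-1}|R-R'|^a(|R|^{-a}+|R'|^{-a}),$$
and for small $a$ the integral of $|R|^{-a}$ is locally bounded on the non-zero polynomials of a given degree.

The Ding functional is $D(\phi):=-\E(\phi)-\log\int e^{-\phi}$. KE metrics minimize it \cite{BBEGZ19}, and we define $\Psi(x):=\min D$ on $X_x$. The functions $\Psi$ are the weights of a metric on a $\Q$-line bundle over $M$. Subtracting the weights of a fixed smooth metric gives a global function $\theta:M\to\R$.

We call $\phi_{FS}+v$ \emph{regular} if $v\in C^\infty(\p^N)$ and $\omega_0+\D v$ is positive definite on $T\p^N$ along $X$. Every bounded psh metric is a decreasing limit of regular ones \cite{CGZ13}. Both $\E$ and $D$ are continuous along such limits.

\section{Construction of an approximate solution}

The aim of this section is to produce, from a KE variety, an almost minimizer of $D$ on every nearby variety.

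\subsection*{Extension of the potential to the ambient space}

Skoda's theorem was combined with the partial $C^0$ estimate by C. Li \cite{L12}. In \cite{GKSS25} this combination is used to prove H\"older continuity of potentials. We need a version that also controls the approximations off the variety.

\begin{prop}\label{amb}
Let $m$ be sufficiently divisible. For $h\in\K$ and $l\geq2$ there is an $\omega_0$-psh function $v_l$ on $\p^N$ such that:
\begin{itemize}
\item $|v_l-u|\leq C/l$ on $X_h$;
\item $v_l$ is smooth, with $C^3$ norm at most $l^C$, on the $l^{-C}$-neighborhood of $X_h$.
\end{itemize}
In particular $|u(p)-u(q)|\leq C\dist_{\p^N}(p,q)^a$.
\end{prop}

\begin{proof}
Let $l\geq(n+2)k$, let $(s_i)$ be an orthonormal basis of $H_k$, and put $\beta=\sum|s_i|_\phi^2$. By Skoda's division theorem \cite{Sk72}, every $S\in H_l$ can be written as $\sum s_iT_i$, with $T_i\in H_{l-k}$ and
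$$\sum_i\int|T_i|^2_\phi\,\beta^{-n-1}d\mu\leq (n+1)\int|S|^2_\phi\,\beta^{-n-2}d\mu .$$
Here the theorem is applied on an affine open subset of $X^{reg}$. The $T_i$ extend to $X$ by the $L^2$ bound and normality. By (\ref{pc0}), the multiplication $H_k\otimes H_{l-k}\to H_l$ therefore has a right inverse of norm at most $Ck^{-n/2}$.

Iterate the case $k=1$ and replace $m$ by $(n+1)m$. We may then also assume:
\begin{equation}\label{gen}
H_1^{\otimes l}\to H_l\mbox{ has a right inverse of norm at most }C(l),\mbox{ for every }l.
\end{equation}

For $z$ in the affine cone over $X_h$, let $e_l(z)\in H_l^*$ be $l^{-n/2}$ times evaluation at $z$. By (\ref{pc0}), $A^{-1}\leq|e_l|\leq A$ on $\Sigma_h$ for a uniform $A$. For $l\geq n+2$ put $k=\lfloor l/(n+2)\rfloor$. Dualizing the right inverse gives
$$e_l=\Lambda_l(e_k\otimes e_{l-k}),\qquad \|\Lambda_l\|\leq C .$$

We extend $e_l$ to a homogeneous polynomial map $P_l:\C^{N+1}\to H_l^*$ of degree $l$. For $l\leq n+1$ we use (\ref{gen}) to choose an extension with bounded coefficients. For $l\geq n+2$ we set $P_l:=\Lambda_l(P_k\otimes P_{l-k})$.

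We claim that for a large uniform $B$,
$$|dP_l|\leq Bl^B\quad\mbox{and}\quad|P_l|\leq A+1$$
within distance $(Bl^B)^{-1}$ of $\Sigma_h$. The second bound follows from the first, and the first is clear for $l\leq n+1$. For larger $l$, both $k$ and $l-k$ are at most $\kappa l$, where $\kappa=1-\frac1{2n+4}$. By induction $|dP_l|\leq2C(A+1)\kappa^B\cdot Bl^B$, which proves the claim for $B$ large.

Now take $v_l:=\frac1{ml}\log(|P_l(z)|^2/|z|^{2l})$. On $\Sigma_h$ this equals $u+\frac1{ml}\log|e_l|^2$, which gives the first property. The second follows from the claim and Cauchy's estimates. Finally, choose $l$ comparable to a small negative power of $\dist(p,q)$ to get the H\"older bound.
\end{proof}

The next Lemma is due to Donaldson and Sun \cite{DS14} for limits of smooth varieties. We include a proof in our setting.

\begin{lem}\label{cpt}
The set $\K$ is compact and $h\mapsto\nu_h$ is weakly continuous on it. If $h_j\to h$ in $\K$, the KE metrics converge smoothly over $X_h^{reg}$. In particular $\delta$ is continuous on $M\times M$.
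\end{lem}

\begin{proof}
Take $h_j\in\K$. Along a subsequence $\nu_{h_j}\to\nu$, and the graded pieces of the ideals of $X_j:=X_{h_j}$ converge to those of an ideal $I$. By (\ref{mass}), $\Sigma_{h_j}$ converges to $\Sigma:=\operatorname{supp}\nu$ in the Hausdorff sense. By (\ref{gen}), the $L^2(\nu_{h_j})$ norm of a homogeneous polynomial of given degree is uniformly comparable to its distance from the ideal of $X_j$. So $I$ is the ideal of $\Sigma$, and $R:=\C[z]/I$ is reduced.

We show that $R$ is normal. Let $F/G$ be a homogeneous element of its normalization, of degree $k\geq0$. Then $|F|\leq A|G|$ on $\Sigma$ for some $A$. Fix a small $r$ and let $\zeta=\zeta_{r^2,r}$. For large $j$, the quotient $F/G$ is bounded on $X_j\cap\{\zeta>0\}$ independently of $r$. H\"ormander's estimate on $X_j^{reg}$ and (\ref{cut}) give $T_j\in H_k$ with
$$\|T_j-\zeta F/G\|^2\leq A'/|\log r|,$$
where $A'$ is independent of $j$ and $r$. Let $j\to\infty$ and then $r\to0$. We find that $F$ lies in the closure of the finite-dimensional space $GR_k$. Hence $F/G\in R$. As $R_0=\C$, the ring $R$ is a normal domain.

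Let $X=\operatorname{Proj}R$, the flat limit of the $X_j$. In local charts over $X^{reg}$, the isomorphisms $\mathcal O(1)\cong-mK_{X_j}$ are given by non-vanishing holomorphic functions. These are locally bounded above and below, because $|u_j|\leq C$, $\mu_j(X_j)=1$ and $\mu_j\geq\omega_0^n/C$. So they subconverge to an isomorphism $\mathcal O(1)\cong-mK_X$, which extends from $X^{reg}$ to $X$ by normality.

By Proposition \ref{amb}, the $u_j$ subconverge uniformly to a bounded solution of the KE equation on $X$. Its volume is finite, so $X$ is log-terminal \cite{BBEGZ19} and K-polystable. Its measure has mass one, so no mass is lost at the singular set. Thus the limit is a point $h\in\K$ and $\nu=\nu_h$. Smooth convergence follows from $\omega_j\geq\omega_0/C$, the equation and the Evans-Krylov estimate.
\end{proof}

\subsection*{A map between nearby fibres}

The Hausdorff distance in $\p^N$ between $X_h$ and $X_{h'}$ is a continuous semialgebraic function of $(h,h')$. By {\L}ojasiewicz, on compact subsets of $Z$ it is bi-H\"older equivalent to the distance between the Hilbert points.

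\begin{lem}\label{map}
Let $h\in\K$ and $h'\in Z$ with $|h-h'|\leq\e$. There is a homogeneous polynomial $G$, of bounded degree and coefficients, with the following properties. Put $\Omega_r=X_h\cap\{|G|>r\}$ and $\Omega'_r=X_{h'}\cap\{|G|>r\}$. Suppose that $r\leq1/C$ and $\e\leq r^C$.
\begin{enumerate}
\item $\Omega_r\subseteq X_h^{reg}$, and there is a holomorphic open embedding $\Phi:\Omega_r\to X_{h'}^{reg}$ whose image contains $\Omega'_{2r}$. It is within $\e r^{-C}$ of the inclusion in $C^1$, and
$$\Phi^*e^{-\phi_{FS}}=(1+O(\e r^{-C}))\,e^{-\phi_{FS}}.$$
\item The complements of $\Omega_r$ and $\Omega'_r$ have $\omega_0$-volume at most $Cr^a$.
\item $\mu(X_h\setminus\Omega_r)\leq Cr^a$. The same holds on $X_{h'}$ if $h'\in\C^*\cdot\K$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness we may work near a point $h_0\in\K$. Take general affine coordinates $w_i=z_i/z_0$. Choose equations $f_{1,h},\dots,f_{N-n,h}$ of $X_h$, regular in $h$, whose Jacobian $J_h$ in the last $N-n$ variables is not identically zero on $X_{h_0}$. Let $G$ be $z_0$ times the homogenization of $J_h$.

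1. Let $p\in\Omega_r$. By the implicit function theorem, near $p$ the zero sets of $f_h$ and $f_{h'}$ are graphs over a ball of radius $r^C$ in the first $n$ variables. The graphs are $\e r^{-C}$-close in $C^1$. The variety $X_{h'}$ has pure dimension $n$ and passes within $C\e^a$ of $p$, so it contains the second graph. Let $\Phi$ match points of the two graphs with the same first $n$ coordinates. By local uniqueness $\Phi$ is well defined and injective. The same construction starting from $X_{h'}$ inverts it on $\Omega'_{2r}$.

Write the section $z_0$ as $g\,(\partial_{w_1}\wedge\dots\wedge\partial_{w_n})^m$. Then $e^{-\phi_{FS}}$ has density $(|g|^2(1+|w|^2))^{-1/m}$. Both $g$ and $1/g$ are regular on the part of the total family where $z_0J\neq0$. So they are polynomials in $w$ and $1/J$, with coefficients regular in $h$. This gives the estimate on the measures.

2. Choose finitely many linear projections $p_i$ to $\p^n$, with centres disjoint from $X_{h_0}$, such that $\omega_0^n\leq C\sum p_i^*\omega_{\p^n}^n$ on all nearby fibres. The norm $G_i$ of $G$ along $p_i$ is a polynomial of fixed degree, and it stays in a compact set of non-zero polynomials. The map $p_i$ sends $\{|G|\leq r\}$ into $\{|G_i|\leq Cr\}$, which has volume at most $Cr^a$.

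3. Put $\zeta=\zeta_{r,2r}$ and $\omega_l=\omega_0+\D v_l$. Integrating by parts,
$$\int(1-\zeta)(\omega^n-\omega_l^n)=-\int(u-v_l)\,\D\zeta\wedge\sum_j\omega^j\wedge\omega_l^{n-1-j}\leq \frac Cl .$$
By part 2, $\int(1-\zeta)\omega_l^n\leq l^Cr^a$. Now take $l$ comparable to a small negative power of $r$.
\end{proof}

\begin{prop}\label{one}
Let $h\in\K$ and let $\e=|h-h'|$ be small. Then
$$\inf_{X_{h'}}D\leq\Psi(\pi(h))+C\e^a ,$$
uniformly for $\pi(h)$ in a compact subset of $U$.
\end{prop}

\begin{proof}
We test $D$ on $\phi'=\phi_{FS}+v_l$ restricted to $X_{h'}$, assuming $\e\leq(r/l)^C$. For the function $v_l$, formula (\ref{En}) integrates the same ambient form over $X_h$ and over $X_{h'}$. This form has $C^1$ norm at most $l^C$ near these varieties. By Lemma \ref{map} and the H\"older continuity of $c$,
$$|\E(\phi')-\E(\phi)|\leq C\e^a+C/l+l^C(\e r^{-C}+r^a).$$
Integrating only over $\Phi(\Omega_r)$, we also get
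$$\int_{X_{h'}}e^{-\phi'}\geq1-C/l-l^C\e r^{-C}-Cr^a .$$
Take $r$ to be a large negative power of $l$, and then $l$ comparable to a small negative power of $\e$.
\end{proof}

\section{A quantitative uniqueness theorem}

B. Berndtsson proved the uniqueness of KE metrics by studying the equality case in his positivity theorem \cite{Be15}. We obtain a stable version in a different way: we apply the inequality itself to perturbed metrics. No vector fields appear, so the estimate is not affected by jumps of the automorphism group.

Let $\X\to\Delta$ be induced by a holomorphic map to $Z$, and let $\phi$ be a bounded psh metric on $-K_{\X/\Delta}$. The positivity theorem \cite{Be09,BP08} says:
\begin{itemize}
\item[(P)] For $k\geq0$ and every holomorphic section $\xi$ of the dual of the bundle $H^0(X_t,L^k)$, the function $\log\|\xi\|_t$ is subharmonic. In particular $-\log\int_{X_t}e^{-\phi}$ is subharmonic.
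\end{itemize}
This holds at singular fibres too, by the following known argument. Upper semicontinuity is Fatou's lemma. Remove from $\X$ a relatively ample divisor that contains the singularities of the fibres but not the fibre $X_{t_0}$. On the resulting Stein manifold apply the optimal extension theorem \cite{GZ15}. It extends any $S_{t_0}$ over a disc centred at $t_0$, with the mean of $\|S_t\|^2$ at most $\|S_{t_0}\|^2$. The extension is holomorphic across the divisor, by the $L^2$ bound and normality. The sub-mean inequality for $\log|\xi(S_t)|$ then gives the one for $\log\|\xi\|_t$.

From now on $\Delta$ is the unit disc and $\av$ is the average over $\partial\Delta$. A holomorphic map from a neighborhood of $\bar\Delta$ to $\pi^{-1}(U)$ is \emph{admissible} if:
\begin{itemize}
\item some linear subspace of codimension $n+1$ misses all the $X_t$;
\item the family has a simultaneous log resolution near $\partial\Delta$.
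\end{itemize}
By the second condition, fibre integrals of smooth ambient functions against $e^{-\phi_{FS}}$ are smooth on $\partial\Delta$.

\begin{prop}\label{disc}
Consider an admissible disc. For $t\in\partial\Delta$, let $\phi_t=\phi_{FS}+v(\cdot,t)$ be regular metrics, with $v$ smooth and $\int e^{-\phi_t}=1$. Let $A_t=\sup\sum|s_i|^2_{\phi_t}$, where $(s_i)$ is an orthonormal basis of $H^0(X_t,L)$. Then
$$\av D(\phi_t)-\inf_{X_0}D\geq0.$$
Suppose that this difference is at most $\e\in(0,1]$ and that $\av\log A_t\leq\log A$. Then there are a measure $\nu_0$ and orthonormal bases on $\partial\Delta$ whose measures $\nu_t$ satisfy
$$\av\big(1_{\{A_t\leq A\}}\,\rho(\nu_t,\nu_0)\big)\leq C(A)\,\e^{1/4}.$$
\end{prop}

\begin{proof}
\textbf{Step 1: the Dirichlet problem} (compare \cite{B16}). Consider the psh metrics on $-K_{\X/\Delta}$ whose upper limits at the boundary are at most $\phi_t$. Let $\phi$ be their regularized upper envelope.

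The competitors are uniformly bounded above. To see this, project from the given linear subspace and apply the maximum principle on the fibres of $\X\to\p^n$, which are curves finite over the disc. Near a smooth point of a boundary fibre the family is a product. Comparison with harmonic functions on half-discs shows that $\limsup\phi\leq\phi_t$ at such a point. For $B_1$ large and $B_2$ much larger,
$$\phi_{FS}+\max\{v(\cdot,t/|t|)+B_2(|t|^2-1),\,-B_1\}$$
is a continuous competitor with the given boundary values. So $\phi$ is bounded. By balayage on the smooth locus, $(\D\phi)^{n+1}=0$.

Hence $\E(\phi_t)$ agrees almost everywhere on $\Delta$ with a harmonic function. By the lower barrier, the lower limits of this function on $\partial\Delta$ are at least $\E(\phi_t)$. Moreover $\E(\phi_t)$ is upper semicontinuous at $0$. Indeed, a regular metric strictly above $\phi_0$ stays above $\phi_t$ for small $t$, its energy is continuous in $t$, and such metrics decrease to $\phi_0$. Therefore
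$$\E(\phi_0)\geq\av\E(\phi_t)=-\av D(\phi_t).$$
Put $F=-\log\int_{X_0}e^{-\phi_0}$. By (P) and Fatou's lemma at the boundary, $F\leq0$. Thus
$$\inf_{X_0}D\leq F-\E(\phi_0)\leq F+\av D(\phi_t).$$
This proves the first assertion. Under the further hypothesis it also gives $-\e\leq F\leq0$.

\textbf{Step 2: a holomorphic frame.} By the Wiener-Masani factorization \cite{WM57}, the bundle $H^0(X_t,L)$ has a frame $S_0,\dots,S_N$ which is holomorphic on $\Delta$, continuous on $\bar\Delta$ and orthonormal on $\partial\Delta$. Together with $\phi$ it defines measures $\nu_t$ for all $t\in\bar\Delta$. The mass of $\nu_0$ lies in $[1,e^\e]$.

Fix a unit vector $b\in\C^{N+1}$, and put $S=\sum b_iS_i$ and $Y=|S|^2_\phi$. Then
\begin{equation}\label{Y}
\int Y\,d\nu_t=1\ \mbox{ on }\partial\Delta,\qquad\int Y\,d\nu_0\geq1,\qquad Y\leq A\ \mbox{ on }X_0 .
\end{equation}
The second statement is (P) applied to the constant sections of the dual frame. For the third, let $H$ be the harmonic extension of $\log A_t$. Then $\frac1m(\log|S|^2-H)$ is a competitor in Step 1.

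\textbf{Step 3: perturbation.} Constants may now depend on $A$. Let $\chi$ be a function on $[0,\infty)$ with $\|\chi\|_{C^2}\leq1$ and $\chi=0$ on $[2A,\infty)$. Put $I(t)=\int\chi(Y)\,d\nu_t$. We claim that
\begin{equation}\label{I}
\av|I(t)-I(0)|\leq C\e^{1/4}.
\end{equation}
Let $g(x)$ be the $C^1$ function that equals $e^x$ for $e^x\leq2A$ and is affine afterwards. For $0<s\leq(2+4A)^{-1}$, define on $\R\times[-1,1]$
$$f(x,w):=g(x)+sw\,\chi(e^x)+2As^2w^2 .$$
Where $e^x<2A$ we have $f_{xx}\geq e^x/2$, $|f_{xw}|\leq se^x$ and $f_{ww}=4As^2$. It follows that $f$ is convex everywhere. Also $0\leq f_x\leq4A$.

Let $w:\bar\Delta\to[-1,1]$ be continuous and harmonic on $\Delta$, and let $0<\eta\leq(4Am)^{-1}$. The bounded metric
$$\phi+\eta f\big(\log|S|^2-m\phi,\;w(t)\big)$$
is a convex function of $(\phi,\log|S|^2,w)$, non-decreasing in the first two entries. So it is psh. By (P), Fatou's lemma, Jensen's inequality and $g(x)\leq e^x$,
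$$-\log\int e^{-\eta f}d\nu_0\leq\eta\,\av\int f\,d\nu_t\leq\eta\big(1+s\av(wI)+2As^2\big).$$
On $X_0$ we have $|f|\leq C$ and $g(\log Y)=Y$, by (\ref{Y}). Using $-\log y\geq1-y$ and (\ref{Y}) again,
$$-\log\int e^{-\eta f}d\nu_0\geq\eta\big(1+s\,w(0)I(0)\big)-C\eta^2-C\e .$$
Since $w(0)=\av w$, the two inequalities give
$$\av\big(w\cdot(I(0)-I)\big)\leq C\Big(s+\frac\eta s+\frac\e{\eta s}\Big).$$
Take $s$ and $\eta$ to be small multiples of $\e^{1/4}$ and $\e^{1/2}$. The boundary values of $w$ are an arbitrary continuous function with values in $[-1,1]$, so (\ref{I}) follows.

\textbf{Step 4: conclusion.} By $S^1$-invariance, $\hat\nu_t(Rb)=\int J_0(R\sqrt Y)\,d\nu_t$, where $J_0$ is the Bessel function. Cut off $y\mapsto J_0(R\sqrt y)$ between $A$ and $2A$. The result has $C^2$ norm at most $C(1+R)^4$. Hence (\ref{I}) gives
$$\av\big(1_{\{A_t\leq A\}}|\hat\nu_t(\xi)-\hat\nu_0(\xi)|\big)\leq C(1+|\xi|)^4\e^{1/4}.$$
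Integrating against $(1+|\xi|)^{-2N-8}$ completes the proof.
\end{proof}

We next include strictly semistable fibres. For smooth varieties, the first assertion below goes back to C. Li \cite{L17}.

\begin{lem}\label{ss}
Let $h\in Z$ and $h_0\in\K$ lie over $x\in U$. Then $\inf_{X_h}D=\Psi(x)$. Moreover, $X_h$ has a minimizing sequence of regular metrics of mass one, with orthonormal bases, such that $\sum|s_i|^2_\phi\leq A_0$ and $\nu\to\nu_{h_0}$. The constant $A_0$ is uniform.
\end{lem}

\begin{proof}
By the Hilbert-Mumford criterion, after changing the basis in $h$ there is a one-parameter subgroup $\lambda$ with $\lambda(t)h\to h_0$ as $t\to0$. A small disc in this family is admissible. Transport a regular metric of $X_h$ to its boundary fibres. Proposition \ref{disc} shows that this metric has $D\geq\Psi(x)$. Hence $\inf_{X_h}D\geq\Psi(x)$.

The measures $e^{-\phi_{FS}}$ on $X_t$ converge weakly to the one on $X_0$. To check this we may use the Fubini-Study metric of a $\lambda(S^1)$-invariant Hermitian form. Then $-\log\int_{X_t}e^{-\phi_{FS}}$ is radial and subharmonic, hence continuous at $0$. So the masses converge. The measures also converge smoothly over $X_0^{reg}$, and weak convergence follows.

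Now take $v_l$ from Proposition \ref{amb} for $h_0$, cut off away from $X_0$. Restrict $(1-\frac1l)v_l$ to $X_t\cong X_h$ and normalize the mass. Let $t\to0$ and then $l\to\infty$. A diagonal sequence has the required properties.
\end{proof}

Combining this Lemma with Proposition \ref{one}, we obtain
\begin{equation}\label{theta}
\theta(\pi(h'))\leq\theta(\pi(h))+C|h-h'|^a\qquad(h\in\K,\ h'\in Z\mbox{ near }h).
\end{equation}
In particular $\theta\circ\pi$ is continuous on the compact set $\K$, so $\theta$ is continuous on $M$.

\begin{cor}\label{osc}
For an admissible disc, let $x_t\in M$ be the class of $X_t$. Then $\e:=\av\Psi(x_t)-\Psi(x_0)$ is non-negative, and
$$\av_t\av_{t'}\delta(x_t,x_{t'})\leq C\e^{1/4}.$$
\end{cor}

\begin{proof}
Fix $\eta>0$. By Lemma \ref{ss} and continuity, $\partial\Delta$ is covered by finitely many open arcs with the following property. On each arc one ambient function gives, after normalization, regular metrics with $D\leq\Psi(x_t)+\eta$ and $A_t\leq2A_0$. Their measures are $\eta$-close to the KE measures modulo $U(N+1)$.

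Join these functions by convex combinations on transition intervals, and normalize the mass. On those intervals $D$ and $A_t$ are bounded independently of the lengths of the intervals. So, if the intervals are short enough, $\av D(\phi_t)\leq\av\Psi(x_t)+2\eta$ and $\av\log A_t\leq\log3A_0$. Apply Proposition \ref{disc} with $A=3A_0$, and let the lengths and then $\eta$ tend to zero. For $\e\geq\frac12$ the estimate is trivial, since $\delta$ is bounded.
\end{proof}

\section{H\"older continuity on the moduli space}

Let $\tilde Z\to Z$ be a resolution. We keep the names $\pi,\Psi,\theta,\delta$ for the pull-backs. Let $\tilde\K$ be the preimage of $\K$, and let $Q$ be a compact semialgebraic neighborhood of it. By {\L}ojasiewicz:
\begin{itemize}
\item[(L)] If $s,s'\in Q$ and $|\pi(s)-\pi(s')|\leq\e$, there are $p,p'\in Q$ with $\pi(p)=\pi(p')$ and $|s-p|+|s'-p'|\leq C\e^a$.
\end{itemize}
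Along a complex line in a chart of $\tilde Z$, a simultaneous log resolution exists outside a discrete set. Small discs whose boundaries avoid this set are admissible. By Corollary \ref{osc} and continuity, $\Psi$ is psh on $\tilde Z$.

\subsection*{The Weil-Petersson potential}

Estimate (\ref{theta}) is one-sided and holds only at points of $\K$. The three circles theorem removes both restrictions.

\begin{proof}[Proof of Theorem \ref{WP}]
Let $\varpi(\e)=\sup\{\theta(x)-\theta(y) : |x-y|\leq\e\}$. Take $x,y$ with $|x-y|\leq\e$ small, and lift them to $s,s'\in\tilde\K$. Take $p,p'$ as in (L). By (\ref{theta}),
$$\theta(p')\leq\theta(s')+C\e^a.$$

Work in one of finitely many charts covering $Q$. There $s\in B(p,r)$ with $r=C\e^a\geq\e$. Put $\Gamma(R)=\sup_{B(p,R)}\Psi$, a convex function of $\log R$. We have $\Psi(s)\leq\Gamma(r)$. By (\ref{theta}) at $s$, we also have $\Gamma(2r)\leq\Psi(s)+Cr^a$. By convexity, for $r'<r$,
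$$\Psi(s)\leq\Gamma(r)\leq\Gamma(r')+Cr^a\log(r/r').$$
For $r'=\e^2/C$ we have $\Gamma(r')\leq\Psi(p)+\varpi(\e^2)+C\e^2$. Hence $\theta(s)\leq\theta(p)+\varpi(\e^2)+C\e^a$. Since $\theta(p)=\theta(p')$, we obtain
$$\varpi(\e)\leq\varpi(\e^2)+C\e^a .$$
The function $\theta$ is continuous, so $\varpi(\e)\to0$ as $\e\to0$. Iteration gives $\varpi(\e)\leq C\sum_{k\geq0}\e^{2^ka}\leq C\e^a$.
\end{proof}

\subsection*{Tian's gauge}

The next step is a Campanato argument. Y. Li \cite{Li21} used an argument of this kind to pass from H\"older potentials to H\"older distances.

\begin{prop}\label{del}
$\delta(x,y)\leq C|x-y|^a$ for all $x,y\in M$.
\end{prop}

\begin{proof}
Work on a complex line in a chart near $Q$. Let $D_r$ be the disc of radius $r$ about a point $t_0$. By Theorem \ref{WP} and Corollary \ref{osc}, for almost every $c\in D_{2r}$ the average of $\delta(c+re^{i\vartheta},c+re^{i\vartheta'})$ over $\vartheta,\vartheta'$ is at most $Cr^a$. Average also over $c$. The map $(\vartheta,\vartheta')\mapsto e^{i\vartheta'}-e^{i\vartheta}$ covers the disc of radius $2$ and has Jacobian at most $1$. Therefore
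$$r^{-4}\int_{D_r}\int_{D_r}\delta(t,t')\leq Cr^a .$$
Sum over the radii $2^{-k}r$, using the triangle inequality and the continuity of $\delta$. We find that the mean of $\delta(t_0,\cdot)$ on $D_r$ is at most $Cr^a$. Two points at distance $r$ have discs that overlap in a fixed proportion. Hence $\delta(s,p)\leq C|s-p|^a$ on $Q$. Finally apply (L), noting that $\delta(p,p')=0$.
\end{proof}

\begin{prop}\label{GH}
Let $h\in\K$ and $|\pi(h)-y|\leq\e$, with $\e$ small. There is $h'\in\K$ over $y$ with $|h-h'|\leq C\e^a$. Moreover, there is a correspondence between $X_h$ and $X_{h'}$ that distorts the KE distances by at most $C\e^a$, and whose related points are $C\e^a$-close in $\p^N$.
\end{prop}

\begin{proof}
\textbf{Step 1: varieties and potentials.} By Proposition \ref{del}, choose $h'$ with $\rho(\nu_h,\nu_{h'})\leq C\e^a$. Primes refer to $X'=X_{h'}$, and $X=X_h$. If $f$ is supported in a unit ball, Fourier inversion gives
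$$\Big|\int f\,d(\nu_h-\nu_{h'})\Big|\leq C\|f\|_{C^{2N+8}}\,\rho(\nu_h,\nu_{h'}).$$
Apply this to bump functions and use (\ref{mass}). It follows that $\Sigma_h$ and $\Sigma_{h'}$ are $C\e^a$-close in the Hausdorff sense. Hence so are $X$ and $X'$, and their Hilbert points are $C\e^a$-close. Thus $|h-ch'|\leq C\e^a$ for some $c\in\C^*$.

Apply Lemma \ref{map} to $h$ and $ch'$. We take $r$ to be so small a power of $\e$ that all the errors $\e^ar^{-C}$ below are positive powers of $\e$. Recall that $u=-\frac1m\log|z|^2$ on $\Sigma_h$, and likewise for $u'$. Since $u$ is uniformly H\"older, we get
$$|u'\circ\Phi-u|\leq\e^ar^{-C}\quad\mbox{on }\Omega_r .$$
Consequently $\Phi^*\mu'=|c|^{2/m}(1+O(\e^ar^{-C}))\mu$. Both $\Omega_r$ and its image have measure $1-O(r^a)$, so $|c|=1+O(\e^a)$. Multiplying $h'$ by $c/|c|$ gives the first assertion. We also have $\Phi^*\mu'=(1+O(\e^a))\mu$.

\textbf{Step 2: metric tensors.} Let $\lambda_i$ be the eigenvalues of $\Phi^*\omega'$ with respect to $\omega$. Let $\chi$ be a smooth ambient cut-off, supported in $\{|G|>r\}$ and equal to $1$ on $\{|G|>2r\}$, with $C^2$ norm at most $Cr^{-2}$. Since $\omega_0\leq C\omega$, we have $|\Delta_\omega\chi|\leq Cr^{-2}$. Take the trace of
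$$\Phi^*\omega'-\omega=(\Phi^*\omega_0-\omega_0)+\D(u'\circ\Phi-u)$$
and integrate by parts against $\chi$. This gives $\int\chi\sum(\lambda_i-1)\,d\mu\leq C\e^a$. By Step 1, $\sum\log\lambda_i=O(\e^a)$. Put $b=\max_i(\sqrt{\lambda_i}-1)_+$. Since $(\sqrt\lambda-1)^2\leq\lambda-1-\log\lambda$, we conclude that
$$\int_{\Omega_{2r}}b^2\,d\mu\leq C\e^a .$$

\textbf{Step 3: distances.} Let $\zeta=\zeta_{2r,4r}$, and let $|\nabla\zeta|$ denote its pointwise Lipschitz constant. By (\ref{cut}), Lemma \ref{map} and Cauchy-Schwarz, $\int|\nabla\zeta|\,d\mu\leq Cr^a$. So $g:=|\nabla\zeta|+b\,1_{\Omega_{2r}}$ has integral at most $C\e^a$.

Let $\gamma$ be a minimal geodesic between $p,q\in\Omega_{4r}$. If $\int_\gamma g<1$, then $\gamma$ stays in $\Omega_{2r}$, and
$$d'(\Phi p,\Phi q)\leq d(p,q)+\int_\gamma g.$$
Otherwise the diameter bound gives the same inequality with $C\int_\gamma g$ as the last term. Now apply (\ref{seg}), and repeat Steps 2 and 3 for $\Phi^{-1}$, with $2r$ in place of $r$. For $W=\Omega_{16r}$ we obtain
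$$\iint_{W\times W}|d'(\Phi p,\Phi q)-d(p,q)|\,d\mu\,d\mu\leq\kappa:=C\e^a .$$
We may assume that $\kappa$ also bounds $\mu(X\setminus W)$, the total variation of $\Phi_*(\mu|_W)-\mu'$, and the displacement of $\Phi$ in $\p^N$.

Put $\tau=\kappa^{1/(8n+1)}$. Declare $p\in X$ and $p'\in X'$ to be related if
$$\mu\{q\in W \mid d(q,p)<\tau,\ d'(\Phi q,p')<\tau\}\geq\tau^{4n}/C .$$
Each $\tau$-ball has measure at least $\tau^{2n}/C$, and each space is covered by $C\tau^{-2n}$ such balls. So every point of either space is related to some point of the other. Given two related pairs, average the integral estimate over the product of their two sets. This bounds the distortion by $4\tau+C\kappa\tau^{-8n}\leq C\tau$. Related points are $C\tau$-close in $\p^N$, because $\omega_0\leq C\omega$ and $\omega_0\leq C\omega'$.
\end{proof}

Proposition \ref{GH} and the diameter bound prove (\ref{up}). The upper bound in Theorem \ref{MT} follows by the triangle inequality, since $d_{GH}$ vanishes on $\mathcal R$.

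\section{The lower bound}

We now recover the complex structure from the metric, with estimates. The ambiguity comes from splittings, as in the smooth case discussed in \cite[Chapter 1]{Sp12}. Write $\End(X)$ for the space of holomorphic endomorphisms of $TX^{reg}$.

\begin{lem}\label{split}
Let $Y$ be a KE $\Q$-Fano variety with complex structure $J$.
\begin{enumerate}
\item $\End(Y)$ has a basis of mutually orthogonal parallel projections.
\item For each involution $\Theta\in\End(Y)$ there is a KE $\Q$-Fano variety $Y^\Theta$, isometric to $Y$, whose complex structure on the regular set is $J\Theta$.
\item If $X$ is K-semistable with polystable degeneration $Y$, then $\dim\End(X)\leq\dim\End(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gamma=\pi_1(Y^{reg})$ is finite \cite{Br21}. Let $\tilde Y$ be the corresponding cover. By \cite{DGP24}, a KE $\Q$-Fano variety has a quasi-\'etale cover which is an isometric product of KE $\Q$-Fano varieties with stable tangent sheaves. So $\tilde Y$ is itself such a product. The factors have simple tangent sheaves and no reflexive $1$-forms. Hence $\End(\tilde Y)$ is spanned by the projections onto the factors. Taking $\Gamma$-invariants gives 1.

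An involution $\Theta$ gives a splitting $\tilde Y=Y_+\times Y_-$ on which $\Gamma$ acts diagonally. Set $Y^\Theta=(Y_+\times\overline{Y_-})/\Gamma$. This proves 2.

For 3, take the degeneration $\X\to\C$ used in Lemma \ref{ss}. The direct image of the reflexive sheaf $\mathcal End(T_{\X/\C})$ is free of rank $\dim\End(X)$. A section that vanishes on $Y^{reg}$ is divisible by $t$. So the fibre of the direct image at $0$ injects into $\End(Y)$.
\end{proof}

Fix a sequence $\tau_j\to0$ of positive numbers. A sequence is \emph{negligible} if it is $O(\tau_j^l)$ for every $l$. Suppose that $X_j\to X$ in $\K$. We identify compact subsets of $X^{reg}$ with subsets of $X_j$ by the nearest point projection. Maps and tensors on $X_j$ need only be defined on each such compact set for large $j$. A sequence of tensors is negligible if each $C^k$ norm on each compact set is negligible. Fix a closed coordinate ball $B\subseteq X^{reg}$.

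\begin{lem}\label{Har}
Let $\sigma_j$ be smooth sections of $L^k$ with $\bar\partial\sigma_j$ negligible. Then there are $S_j\in H^0(X_j,L^k)$ such that $\sup_B|\sigma_j-S_j|$ is negligible.
\end{lem}

\begin{proof}
Subtract from $\sigma_j$ its $L^2(B)$-projection onto $H^0(X_j,L^k)$. Suppose that $\sup_B|\sigma_j|$ is not negligible. Passing to a subsequence and rescaling, we get $\sup_B|\sigma_j|=1$ and $\bar\partial\sigma_j\to0$ smoothly on compact sets.

We claim that the $\sigma_j$ are locally bounded. Suppose instead that $|\sigma_j(p_j)|\to\infty$ with $p_j\to p\in X^{reg}$. The singular set has codimension at least two. So Bertini's theorem gives a smooth connected complete curve $E\subseteq X^{reg}$, cut out transversally by a linear subspace, which contains $p$ and meets the interior of $B$. Deform it to curves $E_j\subseteq X_j$ through $p_j$. The sections $\sigma_j/\sup_{E_j}|\sigma_j|$ subconverge to a non-zero holomorphic section on $E$ that vanishes on an open set. This is impossible.

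Hence the $\sigma_j$ subconverge to a non-zero holomorphic section on $X^{reg}$, which extends to $X$ by normality. Every element of $H^0(X,L^k)$ is a limit of sections on the $X_j$. So the limit is $L^2(B)$-orthogonal to itself, a contradiction.
\end{proof}

\begin{lem}\label{iso}
Let $X_j\to X$ and $X'_j\to X'$ in $\K$. Let $f_j:X_j\to X'_j$ be GH approximations with negligible error, converging to an isometry $f$.
\begin{enumerate}
\item $\Theta:=-J\circ f^*J'$ is an involution in $\End(X)$. It is a smooth limit of complex linear endomorphisms $\Theta_j$ of $TX_j$ with $\bar\partial\Theta_j$ negligible.
\item If $f$ is holomorphic, the distance in $M$ between $X_j$ and $X_j'$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{GSS}, $f$ restricts to a Riemannian isometry of the regular sets. Near a regular point, the distances from $2n$ suitable nearby points $q_i$ are coordinates. Match them with the distances from the points $f_j(q_i)$. This gives local maps that converge smoothly to $f$ and are negligibly close to $f_j$. Patch them by a centre of mass construction into smooth maps $F_j\to f$.

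Near the diagonal, the function $d'_j(F_jp,F_jq)^2-d_j(p,q)^2$ is bounded in every $C^k$ and negligible in $C^0$. By interpolation it is negligible. Hence $F_j^*g'_j-g_j$ is negligible.

Put $J''_j=F_j^*J'_j$. Up to negligible terms, $J''_j$ is $g_j$-parallel and commutes with the curvature endomorphisms of $g_j$. By the KE equation, $J_j$ is a constant multiple of the curvature contracted with $\omega_j$. So $[J_j,J''_j]$ is negligible. The complex linear part of $-J_jJ''_j$ is the required $\Theta_j$.

Now suppose that $f$ is holomorphic. Then $J_j+J''_j\to2J$, and
$$(J_j-J''_j)(J_j+J''_j)=[J_j,J''_j].$$
So $J_j-J''_j$ is negligible. Pull back the basis of $H^0(X'_j,-mK_{X'_j})$ by the complex linear part of $dF_j$, and apply Lemma \ref{Har}. We obtain bases of $H^0(X_j,L)$ converging to the pull-back of the basis on $X'$. In the resulting embedding of $X_j$, the image of $B$ is negligibly close to $X'_j$.

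Fix a large degree $k$. A polynomial of degree $k$ and unit norm that vanishes on $X_j'$ is negligible on the image of $B$. The supremum over $B$ is a uniformly non-degenerate norm on $H^0(X_j,L^k)$. So the polynomial is negligibly close to the ideal of $X_j$. Thus the Hilbert points, and hence their images in $M$, are negligibly close.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{MT}]
Suppose that the lower bound fails for all $C$ and $\alpha$. Scale the distance so that $M\times M$ has diameter at most one. Then there are $x_j,y_j$ with $\tau_j:=\dist((x_j,y_j),\mathcal R)>0$ and
$$d_{GH}(X_{x_j},X_{y_j})<\tau_j^j/j.$$
Pass to a subsequence with representatives $X_j=X_{h_j}\to X$ and $X'_j\to X'$ in $\K$. By (\ref{up}) the limits are isometric, so $\tau_j\to0$. By Proposition \ref{GH}, the GH convergence is compatible with the convergence in $\p^N$. We may assume that the GH approximations $X_j\to X'_j$, which have negligible error, converge to an isometry $f$.

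Let $\mathcal W\subseteq\End(X)$ be the space of smooth limits of endomorphisms $P_j$ of $TX_j$ with $\bar\partial P_j$ negligible. Pass to a subsequence for which $\dim\mathcal W$ is maximal. By Lemma \ref{iso}, $\Theta=-J\circ f^*J'$ belongs to $\mathcal W$.

\textbf{Claim.} There are $h_j^\sharp\in Z$, negligibly close to $h_j$, with $\dim\End(X_{h_j^\sharp})\geq\dim\mathcal W$.

We encode endomorphisms algebraically. The forms $\beta_i$ of type $z_kdz_l-z_ldz_k$ generate $\Omega^1_{\p^N}(2)$. Near $\lim h_j$, choose equations of one degree that cut out $X_h$ and depend regularly on $h$. Wedge the differentials of $N-n$ of them with $n-1$ of the $\beta_i$, and use $\Omega^{N-1}_{\p^N}\cong T_{\p^N}(-N-1)$. This gives twisted vector fields $V_k$, regular in $h$, which generate a twist of $TX_h^{reg}$.

The matrix $\Pi=(\beta_i(V_k))$ has entries in some $H_l$ and has rank $n$ on $X_h^{reg}$. The map $P\mapsto c(P):=(\beta_i(PV_k))$ identifies $\End(X_h)$ with the matrices $c$ over $H_l$ that satisfy
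$$\operatorname{rank}\begin{pmatrix}\Pi&c\end{pmatrix}\leq n,\qquad\operatorname{rank}\begin{pmatrix}\Pi\\c\end{pmatrix}\leq n\qquad\mbox{on }X_h .$$
The spaces $H_k$ form vector bundles over $Z$. So the vanishing of the minors is a system of algebraic equations in $(h,c)$.

Let $P=\lim P_j\in\mathcal W$. Lemma \ref{Har} gives matrices $c_j$ over $H^0(X_j,L^l)$ that are negligibly close to $c(P_j)$ on $B$. In particular $c_j\to c(P)$. The corresponding minors are holomorphic sections that are negligible on $B$, hence negligible in norm. Do this simultaneously for a basis of $\mathcal W$. By {\L}ojasiewicz, there are exact solutions at negligible distance, over a common point $h_j^\sharp$. They are linearly independent for large $j$, because their limits are. This proves the Claim.

Let $Y_j$ be the KE variety with class $\pi(h_j^\sharp)$. By Proposition \ref{GH} it has a representative in $\K$ negligibly close to $h_j$. By Lemma \ref{split}, it carries at least $\dim\mathcal W$ non-zero mutually orthogonal parallel projections. These subconverge to non-zero mutually orthogonal projections on $X$. The limits lie in $\mathcal W$, because $Y_j$ and $X_j$ are negligibly close over $X^{reg}$. So they form a basis of $\mathcal W$. It follows that $\Theta$ is a limit of involutions $\Theta_j^\sharp\in\End(Y_j)$.

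Put $Y'_j=Y_j^{\Theta_j^\sharp}$, and pass to a subsequence converging in $\K$. The composition
$$Y'_j\longrightarrow Y_j\longrightarrow X_j\longrightarrow X'_j$$
is a GH approximation with negligible error. The first maps are isometries, so they subconverge smoothly on the regular set. The second maps, given by Proposition \ref{GH}, converge to the identity of $X$. Since $J\Theta=f^*J'$, the limit of the composition is holomorphic. By Lemma \ref{iso}, the class of $Y'_j$ is negligibly close to $y_j$.

The class of $Y_j$ is negligibly close to $x_j$, and $Y_j$ is isometric to $Y'_j$. Hence $\tau_j$ itself is negligible, which is absurd.
\end{proof}

\section{Some concluding remarks}

By (\ref{up}), the KE Fano varieties of given dimension and degree are covered by $C\e^{-C}$ GH balls of radius $\e$. In particular the metric moduli space has finite Hausdorff dimension.

The exponent $\alpha$ comes from {\L}ojasiewicz inequalities and from the constant in (\ref{pc0}). Our proof does not make it effective, and we do not determine its optimal value. For a given family we expect the best exponent to be governed by the size of the largest bubble, as it is for nodal surfaces.

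\end{document}
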